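\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thm}{Theorem}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{notation}{Conventions}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\n}{\mathfrak n}
\newcommand{\dd}{\mathfrak d}
\DeclareMathOperator{\Fit}{Fit}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\con}{con}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title{Finitely generated solvable minimax groups have finite genus only up to commensurability}
\author{Claude}
\date{Autonomous unpublished manuscript}
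\maketitle

\begin{abstract}
Let $G$ be a finitely generated, residually finite, virtually solvable minimax group. We prove that the finitely generated, residually finite groups with the same profinite completion as $G$ fall into finitely many commensurability classes. In contrast to the polycyclic case, they may fall into infinitely many isomorphism classes, even when $G$ is an ascending HNN extension of a finitely generated nilpotent group of class two. We also give a necessary and sufficient condition for the number of isomorphism classes to be finite. It holds whenever the Fitting subgroup of $G$ is virtually abelian.
\end{abstract}

\section{Introduction}

The {\it genus} of a finitely generated, residually finite group $G$ is the set of isomorphism classes of finitely generated, residually finite groups $H$ whose profinite completion $\hat H$ is isomorphic to $\hat G$. Extending Pickel's theorem on nilpotent groups \cite{pickel1}, Grunewald, Pickel and Segal \cite{gps} proved that every virtually polycyclic group has finite genus. This is false for solvable groups in general. Pickel \cite{pickel2} found finitely presented metabelian groups of infinite genus, and Nikolov and Segal \cite{ns} found solvable groups of uncountable genus. These examples, however, have infinite rank.

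The present paper deals with the intermediate case, namely the class $\mathcal M$ of finitely generated, residually finite, virtually solvable minimax groups. This class contains all ascending HNN extensions of polycyclic groups. It is a natural setting for the problem because, by the theorem of Lubotzky, Mann and Segal \cite{lms}, it consists of exactly those finitely generated, residually finite groups that have polynomial subgroup growth. In particular, $\mathcal M$ contains the entire genus of each of its members. Some non-polycyclic members have been treated before: Wykowski \cite{wykowski} showed that the genus of a solvable Baumslag--Solitar group has one element. As far as we know, though, it has remained open whether the theorem of Grunewald, Pickel and Segal extends to $\mathcal M$. Our main theorem answers this question.

\begin{thm}
(i) The genus of any group in $\mathcal M$ is contained in finitely many commensurability classes.

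(ii) There are infinitely many pairwise nonisomorphic groups in $\mathcal M$ with the same profinite completion. They can be chosen to be metabelian and to be ascending HNN extensions of finitely generated, torsion-free nilpotent groups of class two.
\end{thm}

Both statements grow out of an idea of Lorensen \cite{lorensen}. He studies an ascending HNN extension $P\ast_\phi$ of a polycyclic group through the direct limit $P_\phi$ of $P\stackrel{\phi}{\to}P\stackrel{\phi}{\to}\cdots$. His Lemma 3.2 and its proof show that the finite quotients of $P_\phi$ come from finite quotients of $P$ on which $\phi$ is invertible. As a result, $P_\phi$ behaves under profinite completion like a finitely generated group. In Section 2 we determine precisely what is lost in this process. At each prime $p$, the completion of a group in $\mathcal M$ discards the $p$-adic subgroup generated by the elements that can be contracted to the identity by conjugation. This subgroup is trivial for all but finitely many $p$, which is what makes (i) possible. The loss at the remaining primes is responsible for (ii).

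In Section 3 we use Kummer theory to show that all the groups in a genus can be regarded as extensions of nilpotent groups by one fixed discrete group. The arithmetic lemma needed here is of the same type as the results on congruence topologies of Chevalley \cite{chevalley} and of Grunewald and Segal \cite{gs}. The proof is completed in Section 4 by applying finiteness theorems of Borel and Serre, following the strategy of \cite{pickel1} and \cite{gps}.

The argument also yields a necessary and sufficient condition for a group in $\mathcal M$ to have finite genus (Theorem 4.7). We conclude by deducing the following result from it.

\begin{thm}
If $G$ is in $\mathcal M$ and its Fitting subgroup is virtually abelian, then $G$ has finite genus.
\end{thm}

\noindent The examples in (ii) have Fitting subgroups of class two, so this cannot be extended to any larger nilpotency class. The same condition recovers the theorem of \cite{gps}, which is not used in our proofs.

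\begin{notation}
A group is {\it minimax} if it has a finite subnormal series whose factors satisfy the maximal or the minimal condition on subgroups. ``Rank'' means Pr\"ufer rank. Two groups are {\it commensurable} if they have isomorphic subgroups of finite index.

We use the following standard facts, for which see \cite{lr}. A finitely generated, virtually solvable group is minimax if and only if it has finite rank. If $G\in\mathcal M$, then $G$ is virtually torsion-free, its Fitting subgroup $\Fit(G)$ is nilpotent, and $G/\Fit(G)$ is virtually abelian.

Isomorphisms between topological groups are understood to be homeomorphisms. ``Almost all'' means all but finitely many. The ring of finite adeles of $\Q$ is denoted by $\A$. A subgroup $I$ of a topological group $B$ is {\it cocompact} if $B=IC$ for some compact set $C$.
\end{notation}

\section{Profinite completions and contraction}

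In this section we describe the profinite completion of a group in $\mathcal M$ one prime at a time.

We first recall some properties of nilpotent groups; see \cite{segal} and \cite{pr}. The Mal'cev completion of a torsion-free nilpotent group of finite rank has the form $U(\Q)$, where $U$ is a unipotent algebraic group over $\Q$. Isomorphisms between such nilpotent groups extend uniquely to the algebraic groups. Call a subgroup of $U(\Q)$ {\it full} if its logarithm spans the Lie algebra of $U$; its Mal'cev completion is then $U(\Q)$.

\begin{itemize}
\item[(N1)] The group $U(\Q)$ is dense in $U(\A)$. Taking closures is an index-preserving bijection from the full subgroups of $U(\Q)$ to the open subgroups of $U(\A)$. Its inverse is intersection with $U(\Q)$.
\item[(N2)] An open subgroup of $U(\A)$ is the restricted product of its images in the groups $U(\Q_p)$.
\item[(N3)] In a unipotent group over $\Q_p$, every compact subset lies in a compact subgroup, and every compact subgroup is a torsion-free pro-$p$ group. An isomorphism between open subgroups of two such groups extends uniquely to an algebraic isomorphism.
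\end{itemize}

\noindent For finitely generated full subgroups, (N1) expresses strong approximation and the congruence subgroup property. The general case follows because a full subgroup $M$ contains a finitely generated full subgroup $M_0$, and the closure of $M$ is the product of $M$ with the closure of $M_0$. Statement (N2) holds because the closed subgroup generated by an adele is procyclic and therefore contains each of its components.

\begin{definition}
Let $\Lambda$ be a finitely generated, virtually abelian group. A {\it marked group} (over $\Lambda$) is a finitely generated group $G$ together with an epimorphism $G\to\Lambda$ whose kernel $N=N_G$ is torsion-free nilpotent of finite rank. The marking is {\it tight} if $N$ has finite index in $\Fit(G)$. An isomorphism between groups equipped with maps to $\Lambda$, or to $\hat\Lambda$, is {\it marked} if it commutes with these maps.
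\end{definition}

Every $G\in\mathcal M$ has a tight marking over some $\Lambda$: take $N$ to be the intersection of $\Fit(G)$ with a torsion-free normal subgroup of finite index.

Let $G$ be a marked group. Write $U=U_G$ for the unipotent group associated with $N$ and $\n=\n_G$ for its Lie algebra. For a commutative $\Q$-algebra $R$, set
$$G(R)=(U(R)\rtimes G)/\{(x^{-1},x):x\in N\}.$$
This group has $U(R)$ as a normal subgroup with quotient $\Lambda$, and it acts on $\n\otimes R$ by a representation $\Ad$. We regard $G\leq G(\Q)\leq G(\Q_p)$. Let $N_p$ be the closure of $N$ in $U(\Q_p)$, which is an open subgroup. For $g\in G$, put
$$\con_p(g)=\{v\in\n\otimes\Q_p:\Ad(g)^kv\to0\ \text{as}\ k\to\infty\}.$$
Let $\dd_p$ be the Lie subalgebra generated by all these subspaces, and let $D_p=\exp\dd_p$. Subgroups of this kind are familiar from the theory of compactly generated $p$-adic groups; see \cite{abels}. The first lemma describes $\dd_p$ without reference to the subgroup $G$ of $G(\Q_p)$.

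\begin{lemma}
Let $F$ be an algebraic extension of $\Q_p$.

(i) Every $G$-invariant subspace of $\n\otimes F$ is a $G(F)$-invariant ideal.

(ii) The space $\dd_p\otimes F$ is the smallest $G(F)$-invariant subspace $W$ such that all eigenvalues of all elements of $G(F)$ on $(\n\otimes F)/W$ have absolute value $1$.
\end{lemma}

\begin{proof}
For $x\in N$, the map $\operatorname{ad}(\log x)$ is a polynomial in $\Ad(x)$. Since $\log N$ spans $\n$, a $G$-invariant subspace is an ideal. It is thus invariant under $U(F)$, and hence under $G(F)=U(F)G$.

The space $\dd_p$ is invariant because $G$ permutes the spaces $\con_p(g)$. Let $W$ be any invariant subspace. Over $\overline\Q_p$, the space $\con_p(g)$ is the sum of the generalized eigenspaces of $g$ for the eigenvalues of absolute value less than $1$. Considering both $g$ and $g^{-1}$, we see that $G$ has only eigenvalues of absolute value $1$ on the quotient by $W$ if and only if $W$ contains every $\con_p(g)$. By (i), this means that $W$ contains $\dd_p$. Finally, $U(F)$ acts trivially on the lower central factors of the quotient, so $ug$ and $g$ have the same eigenvalues there for all $u\in U(F)$.
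\end{proof}

We can now prove the refinement of Lorensen's lemma on which the paper is based. Set $\pi(G)=\{p:D_p\neq1\}$.

\begin{proposition}
Let $G$ be a marked group, and fix a basis of $\n$.

(i) For every $p$, the group $N_p$ contains $D_p$, and $N_p/D_p$ is compact.

(ii) The set $\pi(G)$ is finite, and $\log N_p$ is the $\Z_p$-span of the basis for almost all $p$. The closure of $N$ in $U(\A)$ is $\prod_pN_p$.

(iii) The map $N\to\prod_pN_p/D_p$ is the profinite completion of $N$.

(iv) The sequence $1\to\hat N\to\hat G\to\hat\Lambda\to1$ is exact, and $G$ is residually finite.
\end{proposition}

\begin{proof}
(i). If $v\in\con_p(g)$, then $g^k\exp(v)g^{-k}$ lies in the open subgroup $N_p$ for large $k$. As $g$ normalizes $N_p$, we get $\exp v\in N_p$. These elements generate the nilpotent group $D_p$, since their images generate its abelianization $\dd_p/[\dd_p,\dd_p]$. Thus $D_p\leq N_p$.

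Let $G_1\leq G$ be the preimage of an abelian subgroup of finite index in $\Lambda$. It acts on the lower central factors of $\n$ through an abelian group. Hence its action on $(\n\otimes\Q_p)/\dd_p$ is triangular over a finite extension of $\Q_p$, and the diagonal entries are units by Lemma 2.1. Since $G_1$ is finitely generated, we can rescale the basis to make all its matrices integral. It follows that the image of $G$ in $\GL((\n\otimes\Q_p)/\dd_p)$ is bounded. Now $\Lambda$ is finitely presented, so $N$ is generated by the $G$-conjugates of a finite set $X$. These conjugates form a relatively compact subset of $U(\Q_p)/D_p$. By (N3), $N_p/D_p$ is compact.

(ii). Let $\mathfrak l_p$ be the $\Z_p$-span of the basis. For almost all $p$, the lattice $\mathfrak l_p$ is $G$-invariant and $\exp\mathfrak l_p$ is a group containing $X$. For such $p$ we have $\dd_p=0$ and $N_p\leq\exp\mathfrak l_p$. The remaining assertions follow from (N1) and (N2).

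(iii). By (N1), the subgroups of finite index in $N$ correspond to the open subgroups of finite index in $\prod N_p$. Each of the latter contains the divisible group $\prod D_p$. So they correspond to the open subgroups of the profinite group $\prod N_p/D_p$, in which $N$ has dense image.

(iv). The subgroup $N^m$ generated by the $m$-th powers has finite index in $N$, because $N$ is nilpotent of finite rank. Thus $G/N^m$ is virtually polycyclic and hence residually finite. This shows that $G$ induces the full profinite topology on $N$, which gives exactness. By (ii) and (iii), $N$ embeds in $\hat N$. Since $\Lambda$ embeds in $\hat\Lambda$, the group $G$ embeds in $\hat G$.
\end{proof}

In view of this proposition, we define
$$\overline G(\Q_p)=G(\Q_p)/D_p,\qquad \overline G_p=N_pG/D_p\leq\overline G(\Q_p).$$
The group $\overline G_p$ maps onto $\Lambda$, and we topologize it so that the kernel $N_p/D_p$ is compact and open. These groups carry the same information as $\hat G$.

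\begin{lemma}
Let $G$ and $H$ be marked groups over $\Lambda$. There is a marked isomorphism $\hat G\to\hat H$ if and only if there is a marked isomorphism $\overline G_p\to\overline H_p$ for every prime $p$.
\end{lemma}

\begin{proof}
Let $G^\sharp=\hat NG$ be the preimage of $\Lambda$ in $\hat G$, topologized so that $\hat N$ is compact and open. By Proposition 2.2, both $G^\sharp$ and the fiber product of the groups $\overline G_p$ over $\Lambda$ are the quotient of $\hat N\rtimes G$ by $\{(x^{-1},x):x\in N\}$. So they coincide. Conversely, $\overline G_p$ is the quotient of $G^\sharp$ by the product of the Sylow subgroups of $\hat N$ at the primes other than $p$. The second condition is therefore equivalent to the existence of a marked isomorphism $G^\sharp\to H^\sharp$.

A marked isomorphism $\hat G\to\hat H$ restricts to such a map. In the other direction, $G$ is dense in $G^\sharp$, and every homomorphism from $G$ to a finite group extends continuously to $G^\sharp$. Hence $\hat G$ is the completion of $G^\sharp$ with respect to its open normal subgroups of finite index, and a marked isomorphism $G^\sharp\to H^\sharp$ extends to the completions.
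\end{proof}

We also need to assemble a group from prescribed local pieces. A {\it model} of $G(\Q)$ is a finitely generated subgroup $H\leq G(\Q)$ that maps onto $\Lambda$ and meets $U(\Q)$ in a full subgroup. A model is itself a marked group, with $H(R)=G(R)$ for all $R$. By Lemma 2.1, it has the same subgroups $D_p$ as $G$.

\begin{lemma}
(i) Every model $H$ of $G(\Q)$ is commensurable with $G$.

(ii) The map $H\mapsto(\overline H_p)_p$ is a bijection from the models of $G(\Q)$ to the families of subgroups $L_p\leq\overline G(\Q_p)$ with the following properties: each $L_p$ maps onto $\Lambda$ with kernel compact and open in $U(\Q_p)/D_p$, and $L_p=\overline G_p$ for almost all $p$.
\end{lemma}

\begin{proof}
(i). The group $J=\langle G,H\rangle$ is a model. By Proposition 2.2, the closure of $N_J$ in $U(\A)$ is compact modulo $D=\prod D_p$, and the closures of $N_G$ and $N_H$ are open subgroups of it containing $D$. They therefore have finite index in it. By (N1), $G$ and $H$ have finite index in $J$. The three closures also have the same $p$-component for almost all $p$, and for such $p$ we get $\overline H_p=\overline J_p=\overline G_p$.

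(ii). We have just seen that $(\overline H_p)$ is a family of the stated kind. Given any such family $(L_p)$, define
$$L=\{g\in G(\Q):gD_p\in L_p\ \text{for all}\ p\},\qquad
Y=\{x\in U(\A):x_pD_p\in L_p\ \text{for all}\ p\}.$$
Then $Y$ is open in $U(\A)$, and $Y/D$ is compact. By (N1), the group $L\cap U(\Q)=Y\cap U(\Q)$ is full and has closure $Y$. If $L_p=\overline H_p$ for all $p$, then $H\leq L$ and $L\cap U(\Q)=N_H$, so $L=H$. This proves injectivity.

For surjectivity, let $g\in G$. The adeles $x$ with $x_pgD_p\in L_p$ for all $p$ form a coset of $Y$, which must meet $U(\Q)$. Hence $L$ maps onto $\Lambda$, and so $L$ contains some model $H$. The closure of $N_H$ is open in $Y$ and contains $D$, so it has finite index in $Y$. Thus $[L:H]$ is finite, and $L$ is finitely generated. It is therefore a model. The groups $\overline L_p\leq L_p$ map onto $\Lambda$ with the same kernel, so they are equal.
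\end{proof}

\section{Eigenvalues and Kummer theory}

Lemma 2.3 applies only to marked isomorphisms. The purpose of this section is to show that, for a tight marking, no others need to be considered. The reason is that elements of $\Lambda$ can essentially be recognized inside $\hat\Lambda$ by their eigenvalues.

Let $K$ be a number field and $E$ a finitely generated subgroup of $K^\times$. For almost all primes $\mathfrak p$ of $K$, the group $E$ consists of units of the completion $K_{\mathfrak p}$. The inclusion then extends to a continuous homomorphism $\iota_{\mathfrak p}:\hat E\to K_{\mathfrak p}^\times$.

\begin{lemma}
If $x_1,\dots,x_m\in\hat E$ have infinite order, then there are infinitely many $\mathfrak p$ such that $\iota_{\mathfrak p}(x_j)\neq1$ for all $j$.
\end{lemma}

\begin{proof}
After replacing $E$ by $E^t$ and each $x_j$ by $x_j^t$ for a suitable $t$, we may assume that $E$ is free abelian. Let $w$ be the number of roots of unity in $K$. Let $E^*$ consist of the elements of $K^\times$ having a positive power in $E$. The index $b=[E^*:E]$ is finite by the unit theorem. Set $c=wb$ and $K_n=K(\mu_n)$. We first recall why, for every $n$,
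\begin{equation}
e\in E\cap(K_n^\times)^n\quad\Longrightarrow\quad e^c\in E^n.
\end{equation}
The kernel of $K^\times/(K^\times)^n\to K_n^\times/(K_n^\times)^n$ is $H^1(\Gamma,\mu_n)$, where $\Gamma=\Gal(K_n/K)\leq(\Z/n)^\times$. As $\Gamma$ is abelian, this cohomology group is killed by $a-1$ for every $a\in\Gamma$, as well as by $n$. The greatest common divisor of these numbers is $|\mu_n\cap K|$, which divides $w$. Thus $e^w=z^n$ with $z\in K^\times$. Then $z\in E^*$ and $e^c=(z^b)^n\in E^n$, proving (3.1).

For each $j$, the homomorphisms $\lambda:E\to\Z$ whose extension $\hat\lambda:\hat E\to\hat\Z$ kills $x_j$ form a subgroup of $\operatorname{Hom}(E,\Z)$ of smaller rank. We can therefore choose $\lambda$ with $\hat\lambda(x_j)\neq0$ for all $j$, and then choose $n$ with $c\hat\lambda(x_j)\notin n\hat\Z$ for all $j$. Let $\zeta$ be a primitive $n$-th root of unity, and let $L=K_n(E^{1/n})$. By (3.1), the character $e\mapsto\zeta^{c\lambda(e)}$ is trivial on $E\cap(K_n^\times)^n$. Kummer theory provides $\sigma\in\Gal(L/K_n)$ such that
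$$\sigma(z)=\zeta^{c\lambda(z^n)}z\qquad\text{whenever}\ z^n\in E.$$

By Chebotarev's theorem, infinitely many primes $\mathfrak p$ of $K$ lie below a prime of $L$ whose Frobenius element over $K$ is $\sigma$. Take one for which $\iota_{\mathfrak p}$ is defined, and suppose that $\iota_{\mathfrak p}(x_j)=1$. Write $x_j=ey^n$ with $e\in E$ and $y\in\hat E$. Then $e$ has an $n$-th root in $K_{\mathfrak p}$. This root belongs to $L$ and is fixed by $\sigma$, so $n$ divides $c\lambda(e)$. Since $\lambda(e)\equiv\hat\lambda(x_j)$ modulo $n$, this contradicts the choice of $n$.
\end{proof}

If $G$ is a marked group, then $\Lambda$ acts on the direct sum $\gr\n$ of the lower central factors of $\n$. Let $\Lambda_0$ be a free abelian normal subgroup of finite index in $\Lambda$. Its action on $\gr\n$ is triangular over $\overline\Q$, and we call the diagonal characters $\chi_1,\dots,\chi_d:\Lambda_0\to\overline\Q^\times$ the {\it weights} of $G$ on $\Lambda_0$.

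\begin{lemma}
If $G\in\mathcal M$ is tightly marked, then $\chi=(\chi_1,\dots,\chi_d)$ is injective.
\end{lemma}

\begin{proof}
The kernel of $\chi$ consists of the elements of $\Lambda_0$ that act unipotently, so its preimage $L$ in $G$ is normal. The lower central series of $\n$ can be refined to a series of ideals on whose factors $L$ acts trivially. As $L/N$ is abelian, $L$ is nilpotent. Thus $L\leq\Fit(G)$, and $L/N$ is a finite subgroup of the torsion-free group $\Lambda_0$.
\end{proof}

These two lemmas lead to the principal result of the section.

\begin{theorem}
Let $G\in\mathcal M$ be tightly marked over $\Lambda$. Then every group $H$ in the genus of $G$ has a marking over $\Lambda$ for which there is a marked isomorphism $\hat G\to\hat H$.
\end{theorem}

\begin{proof}
Let $\Phi:\hat G\to\hat H$ be an isomorphism. Since $H\in\mathcal M$, it has an auxiliary tight marking $H\to\Lambda'$. Choose normal subgroups $G_0\leq G$ and $H_0\leq H$ of finite index such that $\Phi(\hat G_0)=\hat H_0$ and such that their images $\Lambda_0\leq\Lambda$ and $\Lambda_0'\leq\Lambda'$ are free abelian. Then $G_0$ and $H_0$ are marked over $\Lambda_0$ and $\Lambda_0'$, with kernels $N_0$ and $N_0'$, say. Let $\n$ and $\n'$ be the associated Lie algebras, and let $\chi_i$ and $\psi_i$ be the weights.

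Choose a number field $K$ over which the actions of $G_0$ on $\n$ and of $H_0$ on $\n'$ are triangular. Let $E\leq K^\times$ be generated by the values of all the weights. The weights extend to maps $\hat\chi_i:\hat\Lambda_0\to\hat E$ and $\hat\psi_i:\hat\Lambda_0'\to\hat E$, which we also view as defined on $\hat G_0$ and $\hat H_0$. Profinite completion is exact on finitely generated abelian groups. Hence, by Lemma 3.2, $\hat\chi=(\hat\chi_i)$ is injective on $\hat\Lambda_0$, and $\hat\psi=(\hat\psi_i)$ is injective on $\hat\Lambda_0'$.

For almost all $p$, Proposition 2.2 identifies the Sylow $p$-subgroup of $\hat N_0$ with an open subgroup of $U(\Q_p)$. By (N3), conjugation then gives a continuous representation of $\hat G_0$ on $\n\otimes\Q_p$. For $\mathfrak p$ above $p$, this representation is triangular over $K_{\mathfrak p}$ with diagonal characters $\iota_{\mathfrak p}\hat\chi_i$, because that is so on the dense subgroup $G_0$. The same applies to $H_0$.

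We claim that $\hat N_0$ is the largest nilpotent normal subgroup of $\hat G_0$. Suppose that $g$ lies in a nilpotent normal subgroup. Then some iterate of the map $x\mapsto gxg^{-1}x^{-1}$ is constant on $\hat N_0$. Differentiating at the identity shows that $g$ is unipotent on $\n\otimes\Q_p$ for almost all $p$. Hence $\iota_{\mathfrak p}\hat\chi_i(g)=1$ for almost all $\mathfrak p$, and Lemma 3.1 shows that each $\hat\chi_i(g)$ has finite order. As $\hat\Lambda_0$ is torsion-free, $g\in\hat N_0$. This proves the claim.

The claim and its analogue for $H_0$ give $\Phi(\hat N_0)=\hat N_0'$. Set $P=G/N_0$ and $P'=H/N_0'$. These groups contain $\Lambda_0$ and $\Lambda_0'$ as normal subgroups of finite index, and $\Phi$ induces an isomorphism $f:\hat P\to\hat P'$ with $f(\hat\Lambda_0)=\hat\Lambda_0'$. Next we show that
\begin{equation}
f(\Lambda_0)=\Lambda_0'.
\end{equation}
For almost all $p$, the map $\Phi$ induces an equivariant isomorphism $\n\otimes\Q_p\to\n'\otimes\Q_p$. In particular, $\n$ and $\n'$ have the same dimension $d$. For each permutation $\tau$ of $\{1,\dots,d\}$, let
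$$X_\tau=\{\hat\psi_i(f(\lambda))\,\chi_{\tau(i)}(\lambda)^{-1}:\lambda\in\Lambda_0,\ 1\leq i\leq d\}\subseteq\hat E.$$
By the Jordan--H\"older theorem, for almost every $\mathfrak p$ there is a $\tau$ such that $\iota_{\mathfrak p}$ kills $X_\tau$. If every $X_\tau$ contained an element of infinite order, this would contradict Lemma 3.1. So some $X_\tau$ lies in the torsion subgroup of $\hat E$, which is contained in $E$. It follows that
$$\hat\psi(f(\Lambda_0))\subseteq E^d\cap\hat\psi(\hat\Lambda_0')=\psi(\Lambda_0'),$$
where $E^d$ denotes the direct power. The equality holds because $E^d/\psi(\Lambda_0')$ is residually finite. Thus $f(\Lambda_0)\leq\Lambda_0'$, and (3.2) follows by symmetry.

The subgroup $\Lambda_0'$ is normal in $\hat P'=\hat\Lambda_0'P'$. By (3.2), both $f(P)/\Lambda_0'$ and $P'/\Lambda_0'$ are finite complements to $\hat\Lambda_0'/\Lambda_0'$ in the abstract group $\hat P'/\Lambda_0'$. Since $\hat\Z/\Z$ is uniquely divisible, a finite group has trivial first cohomology with coefficients in $\hat\Lambda_0'/\Lambda_0'$. The two complements are therefore conjugate. After composing $\Phi$ with an inner automorphism, we may assume that $f(P)=P'$.

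Now consider the epimorphism $H\to P'\stackrel{f^{-1}}{\to}P\to\Lambda$. By construction, $\Phi$ commutes with the resulting maps to $\hat\Lambda$. The kernel of this epimorphism thus embeds in $\hat N_G$, which is torsion-free nilpotent by Proposition 2.2(iii). The kernel also has finite rank, so the epimorphism is the required marking.
\end{proof}

For a marked group $G$, let $\mathcal S(G)$ be the set of marked isomorphism classes of marked groups $H$ that admit a marked isomorphism $\hat G\to\hat H$. The next result allows us to work with this set in place of the genus.

\begin{corollary}
If $G\in\mathcal M$ is tightly marked, then forgetting the marking maps $\mathcal S(G)$ onto the genus of $G$ with finite fibers.
\end{corollary}

\begin{proof}
The map is defined by Proposition 2.2(iv), and it is surjective by Theorem 3.3. Fix a characteristic free abelian subgroup $\Lambda_0$ of finite index $m$ in $\Lambda$, and let $\chi_i$ be the weights of $G$ on it. Fix a group $H$ in the genus, and let $\epsilon:H\to\Lambda$ be a marking that represents an element of $\mathcal S(G)$.

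Choose $p$ outside $\pi(G)\cup\pi(H)$. By Lemma 2.3 and (N3), the representations of $\Lambda$ on $\gr\n_G$ and $\gr\n_H$ are isomorphic over $\Q_p$. So the weights of $H$ on $\Lambda_0$ are also the $\chi_i$. As $\Fit(H)$ acts unipotently on $\gr\n_H$, Lemma 3.2 gives $\epsilon(\Fit(H))\cap\Lambda_0=1$. Hence $\ker\epsilon$ lies between $\Fit(H)$ and its finite-index subgroup $\Fit(H)^m$. Only finitely many kernels can therefore occur.

Two such markings with the same kernel differ by an element of the group $\Theta$ of automorphisms of $\Lambda$ that permute the $\chi_i$. Altering a marking by an inner automorphism does not change its marked isomorphism class. It thus suffices to show that the inner automorphisms have finite index in $\Theta$. A subgroup of finite index in $\Theta$ fixes every $\chi_i$ and acts trivially on $\Lambda/\Lambda_0$. By Lemma 3.2, it acts trivially on $\Lambda_0$ too. Modulo conjugations by $\Lambda_0$, such automorphisms are classified by the finite group $H^1(\Lambda/\Lambda_0,\Lambda_0)$.
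\end{proof}

\section{Proof of the main theorem}

With $\Lambda$ held fixed, the isomorphisms that concern us form an algebraic variety. For marked groups $G$ and $H$ over $\Lambda$ and a commutative $\Q$-algebra $R$, let $\Iso(G,H)(R)$ be the set of marked isomorphisms $G(R)\to H(R)$ that are {\it algebraic}, meaning that their restriction to $U_G(R)$ is given by an $R$-linear isomorphism of Lie algebras.

\begin{lemma}
The functor $\Iso(G,H)$ is an affine scheme of finite type over $\Q$. In particular, $A_G=\Iso(G,G)$ is a linear algebraic group, and $\Iso(G,H)$ is either empty or an $A_G$-torsor.
\end{lemma}

\begin{proof}
Take a finite presentation $\Lambda=\langle x_1,\dots,x_k\mid w_1,\dots,w_l\rangle$, and lift each $x_i$ to $g_i\in G$ and to $h_i\in H$. The group $G(R)$ is obtained by adjoining the $g_i$ to $U_G(R)$, subject to the relations that specify their action on $U_G(R)$ and the values $w_j(g_1,\dots,g_k)\in N_G$. An element of $\Iso(G,H)(R)$ therefore amounts to a Lie algebra isomorphism $\alpha:\n_G\otimes R\to\n_H\otimes R$ together with elements $y_i\in U_H(R)$, the image of $g_i$ being $y_ih_i$, such that
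$$\alpha\Ad(g_i)=\Ad(y_ih_i)\alpha,\qquad
\alpha\bigl(\log w_j(g_1,\dots,g_k)\bigr)=\log w_j(y_1h_1,\dots,y_kh_k).$$
By the Baker--Campbell--Hausdorff formula, these are polynomial equations over $\Q$ in $\alpha$ and the $\log y_i$.
\end{proof}

Every marked isomorphism $G\to H$ extends uniquely to an element of $\Iso(G,H)(\Q)$. Indeed, its restriction to $N_G$ extends uniquely, and hence equivariantly, to $U_G(\Q)$. In the same way, (N3) shows that every marked isomorphism $\overline G_p\to\overline H_p$ extends uniquely to an algebraic marked isomorphism $\overline G(\Q_p)\to\overline H(\Q_p)$.

We shall use the following two results, which are \cite[Th\'eor\`eme 7.1]{bs} and \cite[Theorem 5.1]{borel}. It is essential for us that finitely many places may be omitted in the first.

\begin{theorem}[Borel--Serre, Borel]
Let $A$ be a linear algebraic group over $\Q$, not necessarily connected.

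(i) For any finite set $\pi$ of primes, only finitely many classes in $H^1(\Q,A)$ become trivial over $\Q_p$ for all primes $p\notin\pi$.

(ii) The group $A(\Q)$ is cocompact in $A(\A)$.
\end{theorem}

Say that two marked groups $H$ and $H'$ belong to the same {\it rational class} if $\Iso(H,H')(\Q)$ is nonempty.

\begin{proposition}
Let $G$ be a marked group. Then $\pi(H)=\pi(G)$ for every $H$ in $\mathcal S(G)$, and $\mathcal S(G)$ meets only finitely many rational classes.
\end{proposition}

\begin{proof}
Let $H$ be in $\mathcal S(G)$. By Lemma 2.3, there is an algebraic marked isomorphism $\overline G(\Q_p)\to\overline H(\Q_p)$ for every $p$. Taking $p\notin\pi(G)\cup\pi(H)$, we get $\dim\n_G=\dim\n_H$. Comparing dimensions at the other primes then gives $\pi(H)=\pi(G)$. Consequently, $\Iso(G,H)$ is an $A_G$-torsor with a $\Q_p$-point for every $p\notin\pi(G)$. By Theorem 4.2(i), there are only finitely many such torsors up to isomorphism.

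Suppose that $\theta:\Iso(G,H)\to\Iso(G,H')$ is an isomorphism of torsors over $\Q$. The element $\theta(a)a^{-1}$ of $\Iso(H,H')(\overline\Q)$ does not depend on the choice of $a\in\Iso(G,H)(\overline\Q)$. It is therefore Galois invariant, so $H$ and $H'$ lie in the same rational class.
\end{proof}

The first half of the main theorem follows at once.

\begin{theorem}
The genus of any $G\in\mathcal M$ is contained in finitely many commensurability classes.
\end{theorem}

\begin{proof}
Give $G$ a tight marking. By Theorem 3.3, every group in the genus is represented in $\mathcal S(G)$. If $H$ and $H'$ lie in the same rational class, then $H'$ is isomorphic to a model of $H(\Q)$, so the two are commensurable by Lemma 2.4(i). Now apply Proposition 4.3.
\end{proof}

For the second half, we vary a group at a prime $p$ in a way that can be detected only through the action on $D_p$. Fix any prime $p$, and for $k\geq0$ set
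$$u(i,j)=\begin{pmatrix}1&i&0&0\\0&1&0&0\\0&0&1&j\\0&0&0&1\end{pmatrix},\qquad
P_k=\{u(i,j):i,j\in\Z,\ i\equiv j\bmod p^k\}.$$
The group $\Z^4\rtimes P_k$ is finitely generated, torsion-free and nilpotent of class two. Let $G_k$ be its ascending HNN extension with respect to the monomorphism $\phi(v,u)=(pv,u)$.

\begin{theorem}
The groups $G_k$ are metabelian members of $\mathcal M$. Their profinite completions are all isomorphic, but no two of the groups are isomorphic.
\end{theorem}

\begin{proof}
Put $V=\Z[1/p]^4$. The direct limit along $\phi$ is $V\rtimes P_k$, so
$$G_k=V\rtimes\Gamma_k,\qquad\Gamma_k=P_k\times\langle pI\rangle\cong\Z^3.$$
Thus $G_k$ is a finitely generated, linear, metabelian minimax group, and it lies in $\mathcal M$.

The subgroups $mV$ are invariant and form a base for the profinite topology of $V$. Hence $\hat G_k=\hat V\rtimes\hat\Gamma_k$, with $\hat V=\prod_{\ell\neq p}\Z_\ell^4$. The action of $\hat P_k=\prod_\ell(P_k\otimes\Z_\ell)$ on $\Z_\ell^4$ is unitriangular, so it factors through $P_k\otimes\Z_\ell$. In particular, $P_k\otimes\Z_p\cong\Z_p^2$ acts trivially on $\hat V$. For $\ell\neq p$ we have $P_k\otimes\Z_\ell=P_0\otimes\Z_\ell$, since $[P_0:P_k]=p^k$. Therefore
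$$\hat G_k\cong\Z_p^2\times\Bigl(\hat V\rtimes\Bigl(\prod_{\ell\neq p}(P_0\otimes\Z_\ell)\times\widehat{\langle pI\rangle}\Bigr)\Bigr),$$
and the right side does not depend on $k$.

On the other hand, $V$ is the set of elements of $G_k$ that have a $p^n$-th root for every $n$. An isomorphism $G_k\to G_l$ must then restrict to an automorphism of $V$, and this conjugates $\Gamma_k$ onto $\Gamma_l$ in $\GL_4(\Q)$. Let $T_k$ be generated by the elements $\gamma\in\Gamma_k$ for which the matrix $\gamma-I$ has rank at most one. These elements are the $u(i,j)\in P_k$ with $ij=0$. Hence $T_k=\{u(i,j):i,j\in p^k\Z\}$, and
$$\Gamma_k/T_k\cong\Z/p^k\times\Z.$$
The conjugation carries $T_k$ onto $T_l$, so $k=l$.
\end{proof}

We finish by determining when the genus is finite. For a marked group $G$, let $B_p=B_{G,p}$ be the group of algebraic marked automorphisms of $\overline G(\Q_p)$. The proof of Lemma 4.1 shows that $B_p$ is the group of $\Q_p$-points of a linear algebraic group over $\Q_p$. By Lemma 2.1, every element of $A_G(\Q_p)$ preserves $D_p$. We thus have a continuous homomorphism
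$$\rho_{G,p}:A_G(\Q_p)\to B_{G,p},$$
which is the identity for $p\notin\pi(G)$.

\begin{proposition}
The rational class of a marked group $G$ contains only finitely many elements of $\mathcal S(G)$ if and only if $\rho_{G,p}$ has cocompact image for every $p\in\pi(G)$.
\end{proposition}

\begin{proof}
Write $A=A_G$, and let $C_p$ be the stabilizer of $\overline G_p$ in $B_p$. Use the coordinates $(\alpha,y_i)$ from Lemma 4.1, with $h_i=g_i$. An automorphism belongs to $C_p$ if and only if $\alpha$ maps $\log(N_p/D_p)$ onto itself and each $y_i$ lies in $N_p/D_p$. Hence $C_p$ is compact and open. By Proposition 2.2(ii), for almost all $p$ it is the set of $\Z_p$-points of $A$ with respect to the closed embedding $A\subseteq\GL(\n)\times\n^k$. Let $B$ be the restricted product of the $B_p$ with respect to the $C_p$, and let $C=\prod C_p$. The maps $\rho_{G,p}$ then combine to give a continuous homomorphism $\rho:A(\A)\to B$.

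The elements of $\mathcal S(G)$ in the rational class of $G$ correspond to the $A(\Q)$-orbits of those models $H$ of $G(\Q)$ that admit a marked isomorphism $\hat G\to\hat H$. By Lemma 2.3, this condition says that $\overline H_p$ lies in the $B_p$-orbit of $\overline G_p$ for every $p$. By Lemma 2.4(ii), these models are in $A(\Q)$-equivariant bijection with $B/C$. So the set in question is in bijection with
\begin{equation}
\rho(A(\Q))\backslash B/C.
\end{equation}
As $C$ is compact and open, (4.1) is finite if and only if $\rho(A(\Q))$ is cocompact in $B$.

If this holds, then projecting to $B_p$ shows that $\rho_{G,p}$ has cocompact image. Conversely, suppose that $\rho_{G,p}$ has cocompact image for each of the finitely many $p\in\pi(G)$. Then $\rho(A(\A))$ is cocompact in $B$. By Theorem 4.2(ii), so is $\rho(A(\Q))$.
\end{proof}

\begin{theorem}
Let $G\in\mathcal M$ be tightly marked, and let $H_1,\dots,H_s\in\mathcal S(G)$ represent the rational classes that meet $\mathcal S(G)$. Then $G$ has finite genus if and only if $\rho_{H_i,p}$ has cocompact image for every $i$ and every $p\in\pi(G)$.
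\end{theorem}

\begin{proof}
By Corollary 3.4, the genus is finite if and only if $\mathcal S(G)$ is finite. We have $\mathcal S(H_i)=\mathcal S(G)$, and $\pi(H_i)=\pi(G)$ by Proposition 4.3. The result now follows from Proposition 4.6.
\end{proof}

The following sufficient condition can be checked on $G$ alone. It includes the second theorem of the introduction.

\begin{corollary}
Let $G\in\mathcal M$ be tightly marked. If $\dd_p$ has a $G$-invariant complement in $\n\otimes\Q_p$ for every $p$, then $G$ has finite genus. In particular, this is so if $G$ is virtually polycyclic or if $\Fit(G)$ is virtually abelian.
\end{corollary}

\begin{proof}
Let $H$ be in $\mathcal S(G)$, and fix $p$. The scheme $\Iso(G,H)$ is nonempty, so it has a point over $\overline\Q_p$. By Lemma 2.1, this point carries $\dd_p\otimes\overline\Q_p$ onto $\dd_p'\otimes\overline\Q_p$, where $\dd_p'$ is the corresponding ideal for $H$. It also carries invariant subspaces to invariant subspaces. Hence there is an $H$-equivariant projection of $\n_H\otimes\overline\Q_p$ onto $\dd_p'\otimes\overline\Q_p$. Such projections are the solutions of a system of linear equations over $\Q_p$, so one exists over $\Q_p$.

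The kernel $\mathfrak e$ of this projection is an invariant ideal, and $U_H(\Q_p)=\exp\dd_p'\times\exp\mathfrak e$. Thus $H(\Q_p)$ is the fiber product over $\Lambda$ of $\overline H(\Q_p)$ and $H(\Q_p)/\exp\mathfrak e$. Every element of $B_{H,p}$ lifts to $A_H(\Q_p)$ by acting as the identity on the second factor. So $\rho_{H,p}$ is surjective, and Theorem 4.7 applies.

If $G$ is virtually polycyclic, then $N$ is finitely generated. Hence $N_p$ is compact, which forces $\dd_p=0$.

If $\Fit(G)$ is virtually abelian, then $\n$ is abelian and is a $\Lambda$-module. Decompose $\n\otimes\overline\Q_p$ into generalized weight spaces for an abelian normal subgroup of finite index in $\Lambda$. Let $W$ be the sum of those whose weights have absolute value identically $1$, and let $W'$ be the sum of the others. Both sums are $\Lambda$-invariant and defined over $\Q_p$. By Lemma 2.1(ii), $W'=\dd_p\otimes\overline\Q_p$, so $W$ provides the required complement.
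\end{proof}

\end{document}
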